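# R-equivalence and non-archimedean approximation for del Pezzo surfaces and towers of rational varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be algebraically closed of characteristic 0. We prove that any two rational points of a smooth projective geometrically rational variety over $k((t))$ lie on a rational curve defined over $k((t))$. This answers a question of Colliot-Thélène in dimension two, including del Pezzo surfaces of degrees 1, 2 and 3 with arbitrary reduction. We also prove a non-archimedean Runge theorem for sections, which extends weak approximation from the places of a curve to all points of its Berkovich analytification. Both results hold for iterated fibrations with geometrically retract rational fibres.

## 1. Introduction

All fields have characteristic 0, and $k$ is algebraically closed. An *RC variety* is a smooth projective geometrically rationally connected variety. The letter $C$ denotes a smooth projective geometrically connected curve.

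### Known results

Xu [Xu] proved weak approximation at every place for del Pezzo surfaces of degree 1 over $k(C)$ that admit a transversal model. His method attaches curves in a bad fibre to a given section and deforms the result. Other cases of the weak approximation conjecture of Hassett and Tschinkel were proved in [CG, HT, Kn, Ti15, TZ].

That conjecture has now been settled. Wu [Wu], building on [DGX], proves for all RC varieties over real and complex curves the stronger *tight approximation* property of [BW]: holomorphic sections are limits of algebraic sections with prescribed jets. The introduction of [Wu] describes related work of Liu and of Starr–Tian.

A finer local problem lies behind weak approximation. Roth and Starr [RS] showed that weak approximation holds at a place if all points over the completion $k((t))$ are R-equivalent. Colliot-Thélène [CT11, §10] asked whether every RC variety over $\mathbb C((t))$ has a single R-equivalence class. The approximation theorems do not answer this, since they produce sections rather than rational curves in the generic fibre. The best results I know give a positive answer for:

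- varieties with good reduction [Ko04];
- complete intersections of sufficiently low degree [Pi];
- del Pezzo surfaces of degree at least 5, which are rational, and of degree 4 [Ti13, CT14];
- cubic surfaces whose limit in moduli is GIT stable [Ti13].

The weaker statement for zero-cycles was recently proved for all RC varieties [IH, Corollary 1.4].

### New results

Call a smooth projective geometrically integral variety $X$ over a field $E$ a *tower* if there are dominant rational maps
$$X_{\bar E}=X_n\dashrightarrow X_{n-1}\dashrightarrow\cdots\dashrightarrow X_0=\operatorname{Spec}\bar E$$
whose geometric generic fibres are integral and retract rational. Towers are RC by [GHS]. They include all geometrically rational varieties, hence all del Pezzo surfaces. They also include smooth cubic hypersurfaces of dimension at least 2, and RC threefolds birational to a conic bundle or a del Pezzo fibration.

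**Theorem A.** *Let $X$ be a tower over $K=k((t))$. For any $x,y\in X(K)$ there is a $K$-morphism $f:\mathbb P^1\to X$ with $f(0)=x$ and $f(\infty)=y$.*

A *valued field* will mean a field that is complete for a nontrivial non-archimedean absolute value and has residue characteristic 0.

**Theorem B.** *Let $F$ be an algebraically closed valued field. Let $\mathcal X\to C$ be a regular projective model of a tower over $F(C)$. Let $\Sigma\subsetneq C^{\rm an}$ be compact, let $u$ be an analytic section on a neighbourhood of $\Sigma$, and let $Z\subset C$ be a finite subscheme supported in $\Sigma$. Then $u$ is a uniform limit on $\Sigma$ of algebraic sections that agree with $u$ on $Z$.*

For finite $\Sigma$, this is simultaneous weak approximation at the usual places and at absolute values of $F(C)$ extending that of $F$. In the setting of [Xu] it has the following consequence.

**Corollary C.** *Let $\mathcal X\to C$ be a regular projective model of a tower over $k(C)$, and let $\sigma$ be any section. Let $j$ be a section of the smooth locus of $\mathcal X\to C$ over a nonempty finite subscheme $Z$. In the Hilbert scheme of $\mathcal X$, the closure of the set of sections extending $j$ contains a curve that coincides with $\sigma$ over $C\setminus Z$.*

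Thus every section can be deformed to one with any admissible jets after adding a curve in the prescribed fibres only. This contains Xu's theorem, with no transversality hypothesis and with a stronger conclusion than weak approximation.

To my knowledge all three statements are new already for del Pezzo surfaces of degrees 1, 2 and 3. I do not prove them for all RC varieties. Theorem 5.1 reduces that problem to a condition that depends only on $X_{\bar E}$.

### Method

We connect the reductions of two points by an equivariant chain of rational curves in a toroidal model. We lift the chain to analytic maps from open subsets of $\mathbb P^1$. After suitable substitutions, a gluing argument fills the holes in these open sets. Classical weak approximation is an input and is not claimed as new. It follows quickly from the same gluing argument, so we include a proof.

The gluing is a Cartan-type splitting argument, as in Oka theory and field patching [HHK]. Its combination with R-equivalence is in the spirit of [RS] and [GP]. The use of equivariant rational curves comes from [TZ], degeneration of the map to the base from [GHS], and Hensel lifting in toroidal charts from [De].

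## 2. Conventions and quoted results

Non-archimedean analytic spaces are Berkovich spaces. Uniform convergence refers to the chordal metric of a projective embedding. For a point $\eta$ of an analytic curve over $L$, write $\mathcal O_\eta$ for the local ring and $\mathcal H(\eta)$ for the completed residue field. The point has *type 3* if $|\mathcal H(\eta)^*|/|L^*|$ is not torsion. If $\varphi$ is a nonconstant rational function and no positive power of $r$ lies in $|L^*|$, then $\{|\varphi|=r\}$ is a finite set of type 3 points.

We write $x\sim y$ for R-equivalence. A morphism $f:\mathbb P^1\to X$ is *very free* if $H^1(f^*T_X(-2))=0$. On the scheme of very free morphisms, the map $f\mapsto(f(0),f(\infty))$ is smooth, and the same holds in families. Denote its fibre over $(x,y)$ by $M(x,y)$.

We use the following facts.

**(F1)** An RC variety over $k(C)$ has a rational point [GHS].

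**(F2)** If $X$ is RC over a valued field $E$, then $x\sim y$ if and only if $M(x,y)(E)\ne\emptyset$ ([Ko99], [Ko04, Theorem 23]). In particular R-equivalence classes are open in $X(E)$, hence Zariski dense.

**(F3)** If $X$ is RC over any field $E$ and $x,y\in X(E)$, some smooth geometrically irreducible $E$-variety maps to $M(x,y)$. To see this, apply [KS, Theorem 16] to distinct lifts of $x,y$ in $X\times\mathbb P^3$, and parametrize the resulting curves.

**(F4)** If $H$ is henselian of rank one and $M$ is smooth over $H$, then $M(H)$ is dense in $M(\widehat H)$. For a non-rigid point $\eta$ of a smooth curve, $\mathcal O_\eta$ is a henselian field with completion $\mathcal H(\eta)$ [Be, Theorem 2.3.3].

**(F5)** Over a valued field, every finite union of strictly affinoid domains in $C^{\rm an}$ has the form $\{|\varphi|\le1\}$ for a rational function $\varphi$ [FM, Théorème 1]. Hence, if $\emptyset\ne\Sigma\subsetneq C^{\rm an}$ is compact and $W\supset\Sigma$ is open, there is a nonconstant $\varphi$ such that
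$$\Sigma\subset\{|\varphi|\le1\}\subset\{|\varphi|\le r\}\subset W$$
for all $r>1$ close to 1.

Let $u,u'$ be analytic sections of a smooth morphism $\mathcal X\to C$ over an open set. A *bridge* between them is an analytic family of very free morphisms $f_c:\mathbb P^1\to\mathcal X_c$ with $f_c(0)=u(c)$ and $f_c(\infty)=u'(c)$.

## 3. Gluing along a bridge

**Proposition 3.1.** *Let $L$ be a valued field or $\mathbb C$. Let $\mathcal X\to C$ be smooth and quasi-projective over $L$, let $\varphi:C\to\mathbb P^1$ be finite, and let $0<r'<r$. Let $u_0,u_\infty$ be analytic sections near $\{|\varphi|\le r\}$ and $\{|\varphi|\ge r\}$ respectively, joined by a bridge near $\{|\varphi|=r\}$. Let $Z_0,Z_\infty$ be finite subschemes supported in $\{|\varphi|<r\}$ and $\{|\varphi|>r\}$.*

*Then there are algebraic sections that agree with $u_0$ on $Z_0$, agree with $u_\infty$ on $Z_\infty$, and converge uniformly to $u_0$ on $\{|\varphi|\le r'\}$.*

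*Proof.* The Weil restriction of $\mathcal X$ along $\varphi$ is smooth and quasi-projective over $\mathbb P^1$. Its sections over an open set $V$ are the sections of $\mathcal X$ over $\varphi^{-1}(V)$. The bridge induces a bridge, because the tangent bundle along an induced curve is an iterated extension of bundles $f_c^*T_{\mathcal X_c}$. After enlarging $Z_0$ and $Z_\infty$, we may therefore assume that $C=\mathbb P^1$ and that $\varphi=z$ is the coordinate.

Choose $a<r<b$ so close to $r$ that $r'<a$, $Z_0\subset\{|z|<a\}$ and $Z_\infty\subset\{|z|>b\}$, and that both sections and the bridge are defined near $A=\{a\le|z|\le b\}$.

*Charts.* A section of a smooth quasi-projective scheme over a closed disc or annulus $D$ has a neighbourhood isomorphic over $D$ to the product of $D$ with a polydisc. Indeed, vector bundles on $D$ are trivial. So after a change of homogeneous coordinates over $\mathcal O(D)$, the section is the origin of an affine chart. A linear projection onto the relative tangent bundle is étale along the section, and the inverse function theorem applies.

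Take such charts $\Phi_0(z,v)$ around $u_0$ near $\{|z|\le b\}$, and $\Phi_\infty(z,w)$ around $u_\infty$ near $\{|z|\ge a\}$. Also take a chart around the bridge in the relative scheme of very free morphisms. Along the bridge, the derivative of evaluation at $0,\infty$ is surjective, so it has a right inverse over $\mathcal O(A)$. The inverse function theorem gives an analytic family $\Psi(z,v,w,\lambda)\in\mathcal X_z$, defined for $z$ near $A$, small $v,w$ and all $\lambda\in\mathbb P^1$, such that
$$\Psi(z,v,w,0)=\Phi_0(z,v),\qquad \Psi(z,v,w,\infty)=\Phi_\infty(z,w).$$
For small $v,w,\lambda$, write
$$\Psi(z,v,w,\lambda)=\Phi_0\bigl(z,v+\alpha(z,v,w,\lambda)\bigr),$$
$$\Psi(z,v,w,1/\lambda)=\Phi_\infty\bigl(z,w+\beta(z,v,w,\lambda)\bigr).$$
Both $\alpha$ and $\beta$ vanish at $\lambda=0$.

*Splitting.* Let $\mathcal B_\rho$ be the Banach algebra of Laurent series $\sum c_iz^i$ converging on $|z|=\rho$. Its norm is $\max|c_i|\rho^i$ in the non-archimedean case. Over $\mathbb C$ we require absolute convergence and use $\sum|c_i|\rho^i$. By the Cauchy estimates, $\alpha$ and $\beta$ are convergent power series in $v,w,\lambda$ with coefficients in $\mathcal B_a^n$ and $\mathcal B_b^n$ respectively, where $n$ is the relative dimension.

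Let $p(z)$ be a polynomial defining $Z_0$. It is a unit in $\mathcal B_a$. For $e\in\mathcal B_a^n$, split $e/p$ into its nonnegative and negative powers and multiply by $p$. This gives
$$e=e_0-v(e),$$
where $e_0$ is analytic on $|z|\le a$ and vanishes on $Z_0$, and $v(e)$ is analytic on $A$. Similarly, each $e'\in\mathcal B_b^n$ splits as
$$e'=e'_\infty-w(e'),$$
where $e'_\infty$ is analytic on $|z|\ge b$ and vanishes on $Z_\infty$, and $w(e')$ is analytic on $A$. Over $\mathbb C$, "analytic" here means holomorphic in the interior and continuous up to the boundary. The operators $v(\cdot)$ and $w(\cdot)$ are linear and bounded into both $\mathcal B_a^n$ and $\mathcal B_b^n$.

*The gluing equation.* Choose $c_N\in L^*$ with $|c_N|^{1/N}\to1/r$, and put $g_N=c_Nz^N$. Then
$$\epsilon_N=\|g_N\|_{\mathcal B_a}+\|1/g_N\|_{\mathcal B_b}\longrightarrow0.$$
Consider the equations
$$e=\alpha\bigl(z,v(e),w(e'),g_N\bigr),\qquad e'=\beta\bigl(z,v(e),w(e'),1/g_N\bigr).$$
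On a fixed small ball in $\mathcal B_a^n\times\mathcal B_b^n$, the right side has norm and Lipschitz constant $O(\epsilon_N)$. For large $N$, the contraction principle gives a solution of norm $O(\epsilon_N)$.

The equations say that the sections
$$\Phi_0(z,e_0)\ \text{ on }|z|\le a,\qquad \Psi(z,v(e),w(e'),g_N)\ \text{ on }A,\qquad \Phi_\infty(z,e'_\infty)\ \text{ on }|z|\ge b$$
agree on $|z|=a$ and on $|z|=b$. They glue to an analytic section over $\mathbb P^1$, by Tate acyclicity or, over $\mathbb C$, by Morera's theorem. This section is algebraic by GAGA. It has the required restrictions to $Z_0$ and $Z_\infty$, and $e_0\to0$ as $N\to\infty$. ∎

**Corollary 3.2.** *Over a valued field, let $\mathcal X\to C$ be smooth and quasi-projective, with RC generic fibre $X$ and a section $\sigma$. Let $\Sigma\subsetneq C^{\rm an}$ be compact, with boundary a finite set of type 3 points. Let $u$ be an analytic section near $\Sigma$ such that $u(\eta)\sim\sigma(\eta)$ in $X(\mathcal H(\eta))$ for every $\eta\in\partial\Sigma$.*

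*Then $u$ is a uniform limit on $\Sigma$ of algebraic sections that agree with $u$ on any given finite subscheme supported in $\Sigma$.*

*Proof.* For $\eta\in\partial\Sigma$, the smooth $\mathcal O_\eta$-scheme $M(u,\sigma)$ has an $\mathcal O_\eta$-point by (F2) and (F4). So there is a bridge over an open neighbourhood $N$ of $\partial\Sigma$. Apply (F5) to the open set $W=\Sigma\cup N$. Then $\{|\varphi|=r\}\subset N$, and Proposition 3.1 applies with $u_0=u$, $u_\infty=\sigma$ and $r'=1$. ∎

**Corollary 3.3** (known; see [Wu]). *A smooth variety over $k(C)$ that is birational to an RC variety satisfies weak approximation.*

*Proof.* By birational invariance, it suffices to realize finitely many jets of sections of the smooth locus of a regular projective model of an RC variety. The data descend to a countable algebraically closed field, and the scheme of sections with these jets is locally of finite type. So we may assume $k=\mathbb C$.

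Choose a section $\sigma$ by (F1), and a nonconstant $\varphi$ vanishing at the given points. At each zero $c$ of $\varphi$, choose a section $u_c$ over an étale neighbourhood, with the prescribed jet if there is one. For small $r$, the set $\{|\varphi|\le r\}$ is a disjoint union of discs on which the $u_c$ are defined.

By (F3), over a small punctured disc around $c$ there is a surjective holomorphic submersion with connected fibres that parametrizes very free curves from $u_c$ to $\sigma$. It has a smooth section over the circle $|\varphi|=r$. Approximate this section in the $C^1$ topology by a real-analytic map, and reparametrize it to be a section again. It then extends holomorphically to a neighbourhood of the circle and gives a bridge. Apply Proposition 3.1. ∎

## 4. Equivariant chains in a degenerate fibre

**Proposition 4.1.** *Let $G$ be a finite cyclic group, and let $\mathcal Z\to B$ be a projective $G$-equivariant morphism over $k$, with $B$ a smooth quasi-projective variety. Let $b\in B(k)$ be a fixed point, and let $x,y$ be equivariant sections. Suppose that the generic fibre is geometrically integral, birational to an RC variety, and smooth at $x$ and $y$.*

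*Then there are fixed points $x(b)=q_0,\dots,q_l=y(b)$ and equivariant morphisms $c_i:\mathbb P^1\to\mathcal Z_b$ with $c_i(0)=q_{i-1}$ and $c_i(\infty)=q_i$. On each copy of $\mathbb P^1$, the action fixes $0$ and $\infty$.*

*Proof.* Let $m=|G|$, and let $G$ act on a coordinate $z$ by a faithful character $\chi$. After shrinking $B$, choose an étale map $s=(s_1,\dots,s_d):B\to\mathbb A^d$ with $s^{-1}(0)=\{b\}$, where $s_j$ is an eigenfunction of character $\chi^{a_j}$ and $1\le a_j\le m$.

Put $R=k[[\lambda]]$, with trivial action, and choose $\lambda_1,\dots,\lambda_d\in\lambda R$ algebraically independent over $k$. On $U=\mathbb P^1\setminus\{z^m=-1\}$, the functions
$$h_j=\frac{\lambda_jz^{a_j}}{(1+z^m)^2}$$
define an equivariant map $U_R\to\mathbb A^d$. It sends the closed fibre and the two sections $0,\infty$ to the origin, and it sends the generic point to the generic point.

The scheme $U_R\times_{\mathbb A^d}B$ is a smooth curve over $R$ with closed fibre $U$. Let $S$ be the connected component containing that fibre. It is $G$-stable and has two invariant sections $0,\infty$ mapping to $b$. Its generic fibre is connected and has a rational point, so it is geometrically integral. Let $C$ be the smooth projective model of the geometric generic fibre. The action of $G$ on $C$ is faithful.

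Pull back the smooth locus of the generic fibre of $\mathcal Z\to B$ to the function field of $C$. It descends, together with $x$ and $y$, to the function field of $C/G$. By Corollary 3.3, we can approximate $x$ at the image of $0$ and $y$ at the image of $\infty$. After replacing $R$ by some $k[[\lambda^{1/n}]]$, we obtain an equivariant rational map
$$\psi:S\dashrightarrow\mathcal Z$$
over $B$ that sends the generic points of the two sections to $x(b)$ and $y(b)$. The closed fibre of $S$ is still $U$.

Resolve $\psi$ by successively blowing up its finite $G$-stable sets of indeterminacy points. The new closed fibre maps to $\mathcal Z_b$ and is a tree consisting of $U$ and copies of $\mathbb P^1$. The two sections meet it at distinct fixed points, which map to $x(b)$ and $y(b)$. The path between these points is unique. So $G$ preserves each component and each node of this path. The map on $U$ extends to $\mathbb P^1$ because $\mathcal Z_b$ is proper. The components of the path give the $c_i$. ∎

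## 5. Analytic curves and R-equivalence

Call a valued field $L$ *cyclic* if its residue field $k$ is algebraically closed and
$$|L^*|=\Gamma\times|t|^{\mathbb Z},$$
where $\Gamma$ is countable and divisible, and $0<|t|<1$. Fix a coefficient field $k\subset L$. For every $m$, each element of $L^*$ is a power of $t$ times an $m$-th power. One example is $k((t))$. Another is $\mathcal H(\eta)$, for a type 3 point of a curve over an algebraically closed valued field with countable value group.

Consider the following condition on an RC variety $X$ over a field $E$.

> $(*)$ For every algebraically closed valued field $F\supset E$ with countable value group, and every type 3 point $\eta\in\mathbb P^{1,\rm an}_F$, all points of $X(\mathcal H(\eta))$ are R-equivalent.

This condition is preserved by extension of $E$. We verify it for towers in §7.

**Theorem 5.1.** *Let $X$ be an RC variety over a cyclic field $L$. If $X$ satisfies $(*)$, then any two points of $X(L)$ are R-equivalent.*

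The proof occupies this section and the next.

### An auxiliary field

Choose variables $\pi_n$ with $\pi_{nl}^l=\pi_n$. Let $\eta_n$ be the point of the $\pi_n$-line over $L$ given by the Gauss norm with $|\pi_n|=|t|^{1/n}$. Put $\zeta=t/\pi_1$. The henselian field $\mathcal O_{\eta_n}$ has value group $\Gamma\times|t|^{\frac1n\mathbb Z}$, and its subfield $k(\zeta)$ maps isomorphically onto its residue field.

Let $\kappa$ be the algebraic closure of $k(\zeta)$ in $k((\zeta))$. Define $\Omega$ to be the completion of the henselian field
$$\bigcup_n\ \mathcal O_{\eta_n}\otimes_{k(\zeta)}\kappa .$$
Then $\Omega$ has coefficient field $\kappa$, and its value group is countable and divisible. The finite extensions of $\kappa$ and of $\Omega$ are
$$\kappa_m=\kappa(\zeta^{1/m}),\qquad \Omega_m=\Omega(\zeta^{1/m}).$$
The norm $\Omega_m^*\to\Omega^*$ is surjective, because $\Omega^*$ is generated by $\zeta$ and the $m$-th powers.

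**Lemma 5.2.** *Let $X$ be RC over $L$. If $x,y\in X(L)$ are R-equivalent over $\Omega$, they are R-equivalent over $L$.*

*Proof.* By (F2) and (F4), $M(x,y)$ has a point over some $\mathcal O_{\eta_n}\otimes_{k(\zeta)}\kappa$. This field maps to the ring of germs of analytic functions on the annuli $1-\epsilon<|\zeta|<1$ in the $\pi_n$-line. On the first factor the map is restriction. On the second, use that every element of $k((\zeta))$ converges for $0<|\zeta|<1$.

So the constant sections $x,y$ of $X\times\mathbb P^1$ are joined by a bridge over an annulus. Apply Proposition 3.1 with $\varphi=\pi_n$, $Z_0=\{0\}$ and $Z_\infty=\{\infty\}$. ∎

### Filling holes

**Lemma 5.3.** *Let $X$ be an RC variety over $\Omega$ satisfying $(*)$, with a point $x_0\in X(\Omega)$. Let $U\subset\mathbb P^{1,\rm an}_\Omega$ be open and let $u:U\to X^{\rm an}$ be analytic.*

*(a) If $a,b\in\Omega^*$ satisfy $|a|\le|b|$ and $U\supset\{|a|\le|z|\le|b|\}$, then $u(a)\sim u(b)$.*

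*(b) If $U$ contains the Gauss point, then for every $\epsilon>0$ there are $a,b\in U(\Omega)$ with $1-\epsilon<|a|<1<|b|<1+\epsilon$ and $u(a)\sim u(b)$.*

*Proof.* Call a point $\xi$ of the analytic line *$m$-split* if $\Omega_m$ embeds in $\mathcal H(\xi)$ over $\Omega$. Preimages of $m$-split points under rational functions are $m$-split.

*Step 1. Let $D\subset U$ be a compact proper subset of the line whose boundary is a finite set of type 3 points. There is an $m$ with the following property. If $h\in\Omega(w)$ is nonconstant, $h(0),h(\infty)\in D$, and all points of $h^{-1}(\partial D)$ are $m$-split, then $u(h(0))\sim u(h(\infty))$.*

Let $F$ be the completion of $\overline\Omega$. For $\eta\in\partial D$, choose a point $\eta'$ above it over $F$. By $(*)$ and (F2), $M(u(\eta),x_0)$ has a point over $\mathcal H(\eta')$. This field is the completion of the henselian field $\mathcal H(\eta)\overline\Omega$. By (F4), $u(\eta)\sim x_0$ over $\mathcal H(\eta)\Omega_m$ for some $m$. Choose one $m$ that works for all $\eta\in\partial D$. As $\Omega_m/\Omega$ is Galois, the choice of compositum does not matter.

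For $h$ as stated, $u\circ h$ is then R-equivalent to $x_0$ at every boundary point of $h^{-1}(D)$. Corollary 3.2 gives a morphism $\mathbb P^1\to X$ that agrees with $u\circ h$ at $0$ and $\infty$.

*Step 2. Given $m$ and distinct $a,b\in\Omega^*$ with $|a|\le|b|$, there is $h_{a,b}\in\Omega(w)$ such that $h_{a,b}(\infty)=a$, $h_{a,b}(0)=b$, and every $\xi$ with $|h_{a,b}(\xi)|\notin[|a|,|b|]$ is $m$-split.*

Choose $\delta\in\Omega_m$ of norm $b/a$. Write $\delta=c\delta_1$ with $c\in\Omega$ and $|\delta_1|=1$. Choose a unit $\beta\in\Omega_m$ such that the residues of $\beta$ and $\delta_1\beta$ each generate $\kappa_m$ over $\kappa$. This only requires avoiding finitely many proper $\kappa$-subspaces. Put $\alpha=\delta\beta$. Distinct conjugates of $\alpha$ are at distance $|\alpha|$, and likewise for $\beta$. Define
$$h_{a,b}(w)=a\prod_{\gamma\in\operatorname{Gal}(\Omega_m/\Omega)}\frac{w-\gamma\alpha}{w-\gamma\beta}.$$
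It has the required values at $0$ and $\infty$.

Let $\xi\ne\infty$ be a point that is not $m$-split. By Krasner's lemma, in an algebraic closure of $\mathcal H(\xi)$ we have $|w-\gamma\alpha|\ge|\alpha|$ and $|w-\gamma\beta|\ge|\beta|$ for every $\gamma$. Hence
$$|h_{a,b}(\xi)|=|a|\left(\frac{\max(|w|,|\alpha|)}{\max(|w|,|\beta|)}\right)^m\in[|a|,|b|].$$

*Proof of (a).* We may assume $a\ne b$. Choose $r_1<|a|$ and $r_2>|b|$ outside $|\Omega^*|$ with $D=\{r_1\le|z|\le r_2\}\subset U$. Apply Step 1 to $h_{a,b}$.

*Proof of (b).* Every point other than the Gauss point satisfies $|z|>1$, or $|P(z)|<1$ for some monic irreducible $P\in\kappa[z]$. The complement of $U$ is compact. So $U$ contains a set
$$D=\{r_1\le|z|\le r_2,\ \ |P_i(z)|\ge\rho_i\text{ for }1\le i\le l\},$$
where the $P_i\ne z$ are monic irreducible, $r_1<1<r_2$, $\rho_i<1$, and none of these radii lies in $|\Omega^*|$. Take $m$ from Step 1.

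Each root $c\in\bar\kappa^*$ of a $P_i$ has a $\zeta$-adic order $\operatorname{ord}c\in\mathbb Q$. Choose an integer $N$ larger than all these orders. Then choose $e\ge1$ such that every $(\operatorname{ord}c-N)/e$ has reduced denominator divisible by $m$. Put $g(w)=\zeta^Nw^e$.

If $|P_i(g(\xi))|<1$, the residue of $w$ at $\xi$ is algebraic over $\kappa$, of order $(\operatorname{ord}c-N)/e$ for some root $c$. The residue field therefore contains $\kappa_m$, and $\xi$ is $m$-split by Hensel's lemma.

Choose $a',b'\in\Omega$ with
$$\max(r_1,1-\epsilon)<|a'|^e<1<|b'|^e<\min(r_2,1+\epsilon),$$
and put $h=g\circ h_{a',b'}$. The points above $\{|P_i|=\rho_i\}$ are $m$-split by the choice of $g$. The points above $\{|z|=r_1\}$ and $\{|z|=r_2\}$ are $m$-split by Step 2. Step 1 gives the assertion for $a=g(a')$ and $b=g(b')$. ∎

## 6. Proof of Theorem 5.1

Let $x,y\in X(L)$. By Lemma 5.2, it suffices to prove $x\sim y$ over $\Omega$.

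**Step 1: a toroidal model.** Write $X=X_0\otimes_{L_0}L$, where $L_0\subset L$ is finitely generated over $k(t)$. By [AK, Theorem 2.1, Lemma 4.1 and Proposition 4.4], there are a smooth projective model $B$ of $L_0$ and a projective toroidal morphism $\mathcal X\to B$ of strict toroidal embeddings such that:

- the generic fibre has a birational morphism to $X_0$;
- every cone of $\mathcal X$ maps onto a cone of $B$.

We view this as a log smooth morphism of fine saturated (fs) log schemes with Zariski log structures. The *interior* is the locus where the log structure is trivial. By (F2), we may move $x,y$ within their classes so that they lie in the interior, and in the locus where the birational morphism is an isomorphism.

The valuation of $L$ has a centre $b\in B(k)$. Shrink $B$ to an affine neighbourhood on which the boundary is the simple normal crossing divisor $t_1\cdots t_d=0$, with all $t_j(b)=0$. The cone of any point above $b$ maps onto $\mathbb R^d_{\ge0}$. So its lattice maps onto a subgroup of finite index in $\mathbb Z^d$. Choose $m$ such that all these subgroups contain $m\mathbb Z^d$.

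Let $B'\to B$ be the cover $s_j^m=t_j$, and let $b'$ be the point above $b$. Let $\mathcal X'$ be the fs fibre product $\mathcal X\times_BB'$, that is, the normalization of the ordinary fibre product. The morphism $\mathcal X'\to B'$ is projective, log smooth and $\mu_m^d$-equivariant.

**Step 2: a chain in the closed fibre.** Write $t_j=t^{a_j}u_j^m$ with $u_j\in L^*$. Let $L_m=L(t^{1/m})$ and $G=\operatorname{Gal}(L_m/L)=\mu_m$. Let $G$ act on $B'$ and $\mathcal X'$ with weight $a_j$ on $s_j$. Then $s_j=t^{a_j/m}u_j$ is an equivariant $L_m$-point of $B'$. Above it, $x$ and $y$ give equivariant $L_m$-points of $\mathcal X'$. Their centres $\bar x,\bar y$ are fixed $k$-points of $\mathcal X'_{b'}$.

These two $L_m$-points are defined over a finitely generated $G$-stable subfield of $L_m$. By equivariant resolution, that subfield has a smooth projective $G$-model on which both rational maps to $\mathcal X'$ are regular near the centre $b''$ of the valuation. The point $b''$ is a fixed $k$-point above $b'$. Apply Proposition 4.1 to the pullback of $\mathcal X'$ to an invariant neighbourhood of $b''$. We obtain a chain of equivariant rational curves from $\bar x$ to $\bar y$ in $\mathcal X'_{b'}$.

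**Step 3: twisting.** Taking $t^{1/m}=\zeta^{1/m}\pi_m$ identifies $G$ with $\operatorname{Gal}(\Omega_m/\Omega)$ and with $\operatorname{Gal}(\kappa_m/\kappa)$. Put
$$\mathcal Y=(\mathcal X'\otimes_k\kappa_m)/G,\qquad T=(B'\otimes_k\kappa_m)/G,$$
for the diagonal actions. Explicitly, $T\to B_\kappa$ is the cover $\tilde s_j^{\,m}=\zeta^{-a_j}t_j$, and $\mathcal Y$ is the fs fibre product $\mathcal X\times_BT$. Let $Y$ be the fibre of $\mathcal Y$ over the $\kappa$-point of $T$ above $b$.

Write $H^\circ$ for the valuation ring of a field $H$. The equations $\tilde s_j=\pi_m^{a_j}u_j$ define a point $\tau\in T(\Omega^\circ)$. By Galois descent, $x$ and $y$ give points of $\mathcal Y(\Omega^\circ)$ above $\tau$. Their reductions are the $\kappa$-points of $Y$ defined by $\bar x$ and $\bar y$.

The twist of a projective line with two fixed points is $\mathbb P^1_\kappa$ with two rational points. By Step 2, the reductions of $x$ and $y$ are therefore joined by a chain of morphisms $\mathbb P^1_\kappa\to Y$.

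Let $X^{\rm int}$ be the interior of the generic fibre of $\mathcal Y\times_{T,\tau}\operatorname{Spec}\Omega^\circ$. It maps to $X_\Omega$. When we call two of its points R-equivalent, we mean their images in $X(\Omega)$.

**Step 4: local coordinates.** Let $q$ be any point of $Y$, and let $P=\overline{\mathcal M}_{\mathcal Y,q}$ be its characteristic monoid. The lattice dual to $P^{\rm gp}$ is the preimage of $m\mathbb Z^d$ in the corresponding lattice of $\mathcal X$. By the choice of $m$, it surjects onto the lattice of $T$. So the classes of $\tilde s_1,\dots,\tilde s_d$ extend to a basis
$$\tilde s_1,\dots,\tilde s_d,\ y_1,\dots,y_n$$
of $P^{\rm gp}$. Lifting the $y_i$ to $\mathcal M_{\mathcal Y,q}^{\rm gp}$ gives a chart, and hence a strict morphism from a Zariski neighbourhood $V$ of $q$ to $T\times_{\mathbb A^d}\operatorname{Spec}\kappa[P]$.

The relative logarithmic forms $d\log y_i$ are independent at $q$, as one sees by taking residues. So this morphism is log smooth [Ka, Proposition 3.12]. Being strict, it is smooth. After shrinking $V$ and adding coordinates, we get an étale morphism
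$$V\longrightarrow\bigl(T\times_{\mathbb A^d}\operatorname{Spec}\kappa[P]\bigr)\times\mathbb A^l.\tag{1}$$

Fix the values $|\tilde s_j(\tau)|\in(0,1)$. Let $\Pi\subset\mathbb R^n$ be the set of vectors $(\log|y_i|)$ for which every nonzero element of $P$ has absolute value less than 1. It is open and convex. It is nonempty, because the cone of $q$ maps onto $\mathbb R_{\ge0}^d$, so that its interior maps onto $\mathbb R^d_{>0}$. By density, $\Pi$ contains vectors with coordinates in $\log|\Omega^*|$.

Hensel's lemma applied to (1) has two consequences.

(i) Let $H\supset\Omega$ be a henselian field with the same value group. Every point of $Y$ over the residue field of $H$ lifts to a point of $\mathcal Y(H^\circ)$ above $\tau$ with generic point in $X^{\rm int}$.

(ii) For $q\in Y(\kappa)$, the points of $(X^{\rm int})^{\rm an}$ reducing to $q$ form an analytic space isomorphic to
$$\{(y_i)\in\mathbb G_m^{n,\rm an}:(\log|y_i|)\in\Pi\}\times(\text{open unit polydisc}).$$

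**Step 5: points of $X^{\rm int}(\Omega)$ with the same reduction are R-equivalent.** Use the coordinates in (ii). The segment between the images of the two points in $\Pi$ is compact, $\Pi$ is open, and $|\Omega^*|$ is divisible. So we can subdivide the segment at images of $\Omega$-points, finely enough that the coordinate box spanned by each consecutive pair lies in $\Pi$.

Within a box, change the $y_i$ one at a time. Each change takes place along a closed annulus contained in the space (ii), so it preserves the R-equivalence class by Lemma 5.3(a). Likewise, any two $\Omega$-points of an open unit disc lie in a closed annulus inside that disc, centred at a third point. So we can change the remaining coordinates one at a time as well.

**Step 6: lifting the chain.** Let $c:\mathbb P^1_\kappa\to Y$ be one of the curves from Step 3, and let $\eta$ be the Gauss point over $\Omega$. The field $\mathcal O_\eta$ is henselian, with coefficient field $\kappa(z)$ and value group $|\Omega^*|$. By (i), the generic point of $c$ lifts to $X^{\rm int}(\mathcal O_\eta)$. The lift is an analytic map $u$ on a neighbourhood of $\eta$.

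We claim that $u(a)$ reduces to $c(0)$ whenever $a\in\Omega$ and $|a|<1$ is close enough to 1. Take finitely many generators $f$ of the coordinate ring of an affine neighbourhood of $c(0)$ in $\mathcal Y$. Each $u^*f$ lies in $\mathcal O_\eta^\circ$ and has residue $c^*f\in\kappa(z)$, which is regular at $0$. The inequality $|u^*f-c^*f|<1$ holds near $\eta$, hence on an annulus $1-\epsilon<|z|<1$. Also $|c^*f-(c^*f)(0)|<1$ on $|z|<1$. This proves the claim. In the same way, $u(a')$ reduces to $c(\infty)$ when $|a'|>1$ is close enough to 1.

By Lemma 5.3(b), some point of $X^{\rm int}(\Omega)$ reducing to $c(0)$ is R-equivalent to some point reducing to $c(\infty)$. Apply this to each curve of the chain, and use Step 5 at the nodes and at the two ends. We obtain $x\sim y$ over $\Omega$. ∎

## 7. Proofs of the main results

**Lemma 7.1.** *If $|F^*|$ is countable, the conclusion of Theorem B holds for every RC variety $X$ over $F(C)$ satisfying $(*)$. In particular, $X(F(C))$ is then dense in $X(\mathcal H(\eta))$ for every non-rigid point $\eta$.*

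*Proof.* Choose a section $\sigma$ by (F1). Since $\mathcal X$ is regular, both $\sigma$ and $u$ lie in the smooth locus of $\mathcal X\to C$. By (F5), we may enlarge $\Sigma$ to a set $\{|\varphi|\le r\}$ with $r\notin|F^*|$. Its boundary is a finite set of type 3 points $\eta$, and each $\mathcal H(\eta)$ is cyclic. Theorem 5.1 gives $u(\eta)\sim\sigma(\eta)$, so Corollary 3.2 applies. For the last assertion, use (F4) and take $\Sigma=\{\eta\}$. ∎

**Lemma 7.2.** *Every tower satisfies $(*)$.*

*Proof.* Let $F$ and $\eta$ be as in $(*)$, and put $H=\mathcal H(\eta)$.

First suppose that $X$ is geometrically retract rational. Then the identity of some dense open $V\subset X_F$ factors through an open subset of an affine space. So any two points of $V(H)$ are joined in $X$ by the image of a line. Every R-equivalence class meets $V(H)$ by (F2). Thus $(*)$ holds for geometrically retract rational varieties over any field.

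Now let $X$ be a tower over $F$. We show by induction on its length that $X(F(z))$ is dense in $X(H)$. This property is birationally invariant among smooth varieties. So we may assume that the first map of the tower is a morphism $X\to X'$ of smooth projective varieties. Over a dense open $V\subset X'$, it is smooth with geometrically retract rational fibres.

Let $W\subset X(H)$ be nonempty and open. Its image contains a nonempty open subset of $V(H)$. By induction, this image contains a point $v\in V(F(z))$. The fibre $X_v$ is a variety over $F(z)$ that satisfies $(*)$ by the first case. Lemma 7.1 gives an $F(z)$-point in the nonempty open set $W\cap X_v(H)$. This completes the induction.

By (F2), every R-equivalence class of $X(H)$ therefore contains a point given by a morphism $g:\mathbb P^1_F\to X$. The $H$-morphism $\lambda\mapsto g(\lambda z)$ joins that point to $g(0)\in X(F)$. All points of $X(F)$ are R-equivalent, because $X$ is rationally connected and $F$ is algebraically closed. ∎

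**Proof of Theorem A.** The field $k((t))$ is cyclic. Apply Lemma 7.2, Theorem 5.1 and (F2). ∎

**Proof of Theorem B.** If $|F^*|$ is countable, combine Lemmas 7.1 and 7.2. In general, choose $\varphi$ and $r>1$ as in (F5), with $r\in|F^*|$ and with $u$ defined on $\{|\varphi|\le r\}$. The curve, the model, the tower structure, $Z$, $\varphi$ and the restriction of $u$ to this affinoid involve only countably many elements of $F$. They are therefore defined over an algebraically closed valued subfield with countable value group. Apply the first case to $\{|\varphi|\le1\}$ over that subfield, and extend scalars. ∎

**Proof of Corollary C.** Let $F$ be the completed algebraic closure of $k((\lambda))$. Let $\Sigma_1\subset C_F^{\rm an}$ be the affinoid of points whose reduction lies outside $Z$. Define $u$ to be $\sigma$ near $\Sigma_1$, and to be a local extension of $j$ near each point of $Z$, on disjoint neighbourhoods.

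Use a projective embedding defined over $k$, and apply Theorem B to the union of $\Sigma_1$ and the support of $Z$. We get a section $\sigma'$ over $F$ that extends $j$ and has distance less than 1 from $\sigma$ on $\Sigma_1$. Thus $\sigma'|_{\Sigma_1}$ extends to a formal section over $(C\setminus Z)\otimes F^\circ$ whose reduction is $\sigma$.

By properness, the $F$-point $[\sigma']$ of the Hilbert scheme specializes to a $k$-point. This point lies in the closure of the locus of sections extending $j$, and its curve coincides with $\sigma$ over $C\setminus Z$. ∎
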